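\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathbf F}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\DD}{\mathbf D}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\XX}{\mathbf X}
\newcommand{\aal}{\boldsymbol\alpha}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Polynomial inverse theorems for solvable groups]{Polynomial inverse theorems for product sets in solvable groups of bounded exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the polynomial Freiman--Ruzsa conjecture for solvable groups of bounded exponent and bounded derived length: in such a group, a finite set $A$ with $|AA|\le K|A|$, where $K\ge2$, is covered by $K^{O(1)}$ cosets of a subgroup of cardinality at most $|A|$. We also prove an approximate form of the polynomial Bogolyubov conjecture in these groups.
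\end{abstract}

\maketitle

\section{Introduction}

The \emph{inverse product set problem} asks for a description of the finite subsets $A,B$ of a group $G$ for which $|AB|\le K|A|^{1/2}|B|^{1/2}$. Tao \cite[Theorem 4.6]{tao} showed that such sets are covered by $K^{O(1)}$ translates of a $K^{O(1)}$-approximate group of comparable size. He went on to describe the approximate subgroups of Heisenberg groups without $2$-torsion in terms of additive approximate groups, again with polynomial losses \cite[Theorem 7.12]{tao}. He also suggested that nilpotent and perhaps solvable groups could be reached from the abelian theory by splitting along a normal subgroup. In this paper we carry out that programme, with polynomial bounds, for groups of bounded exponent.

In bounded exponent one expects approximate groups to be close to genuine subgroups. Qualitatively this is a theorem of Hrushovski \cite{hru} (see also Breuillard, Green and Tao \cite{bgt}), whose proof gives no bound. For abelian groups, Gowers, Green, Manners and Tao \cite{ggmt1,ggmt2} obtained polynomial bounds, settling the polynomial Freiman--Ruzsa conjecture of Marton. The known bounds for nilpotent and solvable groups are weaker. Tao's Freiman theorem for solvable groups of bounded derived length \cite{tao-solv} does not give polynomial bounds. For residually nilpotent groups, Tointon \cite{toi-res} has a structure theorem with $\exp(K^{O(1)})$ cosets. For nilpotent groups of step $s$ he covers a $K$-approximate group $\Gamma$ by $\exp(O_s(\log^{O(s)}2K))$ translates of a coset nilprogression, whose size is bounded by $\exp(K^{O_s(1)})|\Gamma|$ \cite{toi-log}. In step $2$ and bounded exponent, Jing, Kong and Roy \cite{jkr} recently bounded the subgroup generated by a set of small tripling, a problem in which an exponential loss is unavoidable. We are not aware of an earlier proof of the analogue of Marton's conjecture even for groups of step $2$.

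We prove the following. Let $G$ be solvable of derived length at most $\ell$, with $x^m=1$ for all $x\in G$, and let $K\ge2$. \emph{If $|AB|\le K|A|^{1/2}|B|^{1/2}$, then there are a subgroup $H$ and a set $X$ with}
\[
A\subset XH,\qquad B\subset HX,\qquad |H|\le\min(|A|,|B|),\qquad |X|\le K^{O_{m,\ell}(1)}
\]
(Theorem \ref{main}). Thus in these groups the approximate group in Tao's theorem can be replaced by a genuine subgroup. The same is true in his Balog--Szemer\'edi--Gowers theorem. The result covers Heisenberg groups of bounded exponent (with or without $2$-torsion), unitriangular groups of fixed dimension over rings of characteristic $m$, the lamplighter groups $\F_2\wr\F_2^n$, the powers $F^n$ of a finite solvable group $F$, and all groups of exponent $3$.

The induction on the derived length requires a stronger statement: for large $K$, the set $AB$ contains a proportion $K^{-\eps}$ of some coset of size at least $K^{-O_{m,\ell,\eps}(1)}|A|$ (Corollary \ref{bog}). This appears to be new even in $\F_2^n$. There it says that a sum of two sets of density $1/K$ has density $K^{-\eps}$ in an affine subspace of codimension $O_\eps(\log K)$. If one asks instead for a whole subspace inside a bounded sumset, the best known codimension is $O(\log^2K)$ \cite{hkl,prs}.

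In Section \ref{spread-sec} we prove the stronger statement for vector spaces. The argument uses the theorem of \cite{ggmt2}, together with a dual form of the array argument of that paper in which differences take the place of sums. The plan of improving a constant step by step resembles that used by Cohen and Zakharov \cite{cz} for sets of moderate doubling. In Section \ref{ext-sec} we pass to extensions with abelian kernel. Here we borrow a stopping argument of Sanders \cite{sanders}, and the pigeonhole argument behind the asymmetric Balog--Szemer\'edi--Gowers theorem \cite[\S2.6]{tv}. The new ingredient is a strictly convex potential which forces a subgroup of the kernel to be almost normal. Section \ref{inv-sec} completes the induction.

The natural conjecture is that the bound $K^{O_m(1)}$ holds in \emph{every} group of exponent $m$. We do not prove this: our exponent depends on $\ell$, and we do not treat non-solvable groups.

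\section{Setup and notation}

All groups are discrete, the sets $A,B$ are finite and non-empty, and random variables take finitely many values. A group has \emph{exponent $m$} if $x^m=1$ for all its elements $x$. Constants in the $O()$ notation are absolute unless a subscript or the text indicates otherwise.

\begin{definition}[Approximate groups]
A \emph{$K$-approximate group} is a finite symmetric set $\Gamma$ containing $1$ such that $\Gamma^2$ is covered by at most $K$ left translates of $\Gamma$. In particular $|\Gamma^n|\le K^{n-1}|\Gamma|$.
\end{definition}

We write $\HH$ and $\II$ for Shannon entropy and mutual information. The symbol $U_S$ denotes a uniform element of $S$, independent of everything else. If $W$ is a finite subgroup and $WZ$ denotes the coset containing $Z$, then
\begin{equation}\label{blur}
\HH(U_WZ)=\HH(WZ)+\log|W|=\HH(Z)+\log|W|-\HH(Z\mid WZ).
\end{equation}

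We shall use three results from the literature.

\begin{theorem}[{\cite[Lemma 3.2, Theorems 4.6 and 5.4]{tao}}]\label{taothm}
Let $A,B$ be subsets of a group, and let $K\ge2$.
\begin{itemize}
\item[(i)] The distance $d(A,B):=\log(|AB^{-1}|/|A|^{1/2}|B|^{1/2})$ is symmetric and obeys the triangle inequality.
\item[(ii)] If $|AB|\le K|A|^{1/2}|B|^{1/2}$, then $A\subset X\Gamma$ and $B\subset\Gamma X$, where $|X|\le K^{O(1)}$ and $\Gamma$ is a $K^{O(1)}$-approximate group with $|\Gamma|\le K^{O(1)}|A|^{1/2}|B|^{1/2}$.
\item[(iii)] If $ab=a'b'$ has at least $|A|^{3/2}|B|^{3/2}/K$ solutions with $a,a'\in A$ and $b,b'\in B$, then there are a $K^{O(1)}$-approximate group $\Gamma$ and elements $x,y$ such that $|A|$, $|B|$, $|\Gamma|$, $|A\cap x\Gamma|$ and $|B\cap\Gamma y|$ agree up to factors of $K^{O(1)}$.
\end{itemize}
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.1 and 1.3]{ggmt2}}]\label{pfr}
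Let $V$ be a finite vector space over $\F_p$.
\begin{itemize}
\item[(i)] If $A\subset V$ and $|A+A|\le K|A|$ with $K\ge2$, then $A$ is covered by $K^{O_p(1)}$ cosets of a subspace of size at most $|A|$.
\item[(ii)] If $T$ is a random variable in $V$ and $T'$ is an independent copy, then there is a subspace $H$ with
\[
2\HH(T+U_H)-\HH(T)-\log|H|\le O_p\big(\HH(T-T')-\HH(T)\big).
\]
\end{itemize}
\end{theorem}

\begin{theorem}[{\cite[Corollary 4.18]{hru}, \cite[Theorem 6.15]{bgt}}]\label{hruthm}
If $\Gamma$ is a $K$-approximate subgroup of a group of exponent $m$, then $\Gamma^4$ contains a subgroup $H$ with $|\Gamma|\le O_{K,m}(|H|)$.
\end{theorem}

The last of these will be needed only for bounded $K$. Next we record some standard facts about normal subgroups, as in the proof of \cite[Lemma 7.7]{tao}.

\begin{lemma}[Fibres]\label{fibres}
Let $\Gamma\subset G$ be a $K$-approximate group with $K\ge2$. Let $\pi:G\to G/N$ be a quotient map, and put $\Lambda:=|\Gamma^2\cap N|$.
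\begin{itemize}
\item[(i)] $\pi(\Gamma)$ and $\Gamma^2\cap N$ are $K^3$-approximate groups.
\item[(ii)] A coset of $N$ contains at most $\Lambda$ elements of $\Gamma$ and at most $K\Lambda$ elements of $\Gamma^2$. Also $|\Gamma|\le\Lambda|\pi(\Gamma)|\le K^2|\Gamma|$.
\item[(iii)] If $A\subset\Gamma$ and $|A|\ge K^{-M}|\Gamma|$, then at least $K^{-M-3}|\pi(\Gamma)|$ cosets of $N$ each contain at least $K^{-M-3}\Lambda$ elements of $A$.
\end{itemize}
\end{lemma}

\begin{proof}
If $y\in x\Gamma$ then $x\Gamma\cap yN\subset y(\Gamma^2\cap N)$. Since $\Gamma^n$ is covered by $K^{n-1}$ translates of $\Gamma$, this gives (i) and (ii), the last bound coming from $\Lambda|\pi(\Gamma)|\le|\Gamma^3|$. In (iii), the remaining cosets contain at most $K^{-M-3}\Lambda|\pi(\Gamma)|\le|A|/2$ elements of $A$. So there are at least $|A|/2\Lambda\ge K^{-M-3}|\pi(\Gamma)|$ cosets of the required kind.
\end{proof}

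If $A,B$ lie in a $K$-approximate group $\Gamma$, let $P_C=P_C(A,B)$ be the set of elements with at least $K^{-C}|\Gamma|$ representations $ab$, where $a\in A$ and $b\in B$. Suppose that $A'\subset A$ and $B'\subset B$ each have at least $K^{-M}|\Gamma|$ elements. Since $|\Gamma^2|\le K|\Gamma|$, we have
\begin{equation}\label{popular}
\PP(U_{A'}U_{B'}\notin P_{2M+2})\le1/K.
\end{equation}

\begin{definition}[Bogolyubov property]\label{bogdef}
A class of groups has the \emph{Bogolyubov property} if for each $\eps>0$ there is $C\ge2$ such that the following holds. Let $G$ be in the class, let $K\ge C$, let $\Gamma\subset G$ be a $K$-approximate group, and let $A,B\subset\Gamma$ each have at least $|\Gamma|/K$ elements. Then there are a finite subgroup $H$ and an element $x\in G$ with
\[
|H|\ge K^{-C}|\Gamma|,\qquad|Hx\cap P_C(A,B)|\ge K^{-\eps}|H|.
\]
The \emph{weak Bogolyubov property} is the same statement with $H$ only required to be a $K^\eps$-approximate group.
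\end{definition}

\begin{remark}\label{rescale}
Replacing $K,\eps$ by $K^M,\eps/M$, we obtain the same conclusion when $\Gamma$ is a $K^M$-approximate group and $|A|,|B|\ge K^{-M}|\Gamma|$. The constant $C$ then depends on $M$ as well.
\end{remark}

The following lemma converts entropy estimates into statements of this kind.

\begin{lemma}[Rich cosets]\label{rich}
Let $W$ be a finite subgroup, and suppose that $\HH(U_WZ)-\HH(Z)\le\sigma$ and $\PP(Z\in P)\ge0.99$. Let $R$ be the union of the cosets $Wz$ with $|Wz\cap P|\ge e^{-100(\sigma+1)}|W|$. Then $\PP(Z\in R)\ge0.98$.
\end{lemma}

\begin{proof}
Let $\theta:=\PP(Z\in P\setminus R)$. Using \eqref{blur} and conditioning on whether this event occurs, we get
\[
\log|W|-\sigma\le\HH(Z\mid WZ)\le\log2+\log|W|-100(\sigma+1)\theta.
\]
Hence $\theta\le0.01$.
\end{proof}

\section{Spread random variables in vector spaces}\label{spread-sec}

In this section $V$ is a finite vector space over $\F_p$. A \emph{source} is a pair $(X,\alpha)$ of random variables with $X\in V$. Its \emph{deficiency} is
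\[
\DD(X\mid\alpha):=\log|V|-\HH(X\mid\alpha)\ge0.
\]
We use the same notation in powers, quotients and subspaces of $V$. Deficiency obeys the chain rule. It does not decrease under further conditioning, and does not increase under surjective affine maps.

\begin{definition}[Spread sources]
A source is \emph{$\delta$-spread} if
\[
\DD(X\bmod H\mid\alpha)\le\delta\log|V/H|
\]
for every subspace $H\le V$. Taking independent copies $(X_i,\alpha_i)$ of the source, we set
\[
\Delta(X\mid\alpha):=\DD(X_1-X_2,\dots,X_{p-1}-X_p\mid\alpha_1,\dots,\alpha_p).
\]
\end{definition}

Trivially $\Delta(X\mid\alpha)\le p\,\DD(X\mid\alpha)$. Our aim is to replace $p$ by an arbitrarily small constant when the source is sufficiently spread.

Let $E:=\{1,\dots,p\}^2$, and let $(\XX,\aal)=(X_{rc},\alpha_{rc})_{(r,c)\in E}$ be an array of independent copies of the source. Thus $\XX\in V\otimes\F_p^E$. Given linear forms $\phi,\phi_1,\dots,\phi_s$ on $\F_p^E$, with $s\ge0$ and $\phi$ outside the span of the $\phi_i$, we call
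\[
\big(\phi(\XX),\ (\phi_1(\XX),\dots,\phi_s(\XX),\aal)\big)
\]
a \emph{derived source}. A source is \emph{strongly $\delta$-spread} if all its derived sources are $\delta$-spread. It is then $\delta$-spread itself. We shall freely add or remove conditioning on variables that are independent of all the others present.

Given $H\le V$, fix coset representatives. Let $X^H\in H$ be the difference between $X$ and the representative of $X+H$, and let $\alpha^H:=(\alpha,X+H)$. Then $(X^H,\alpha^H)$ is a source in $H$, and the chain rule gives
\begin{equation}\label{restrict}
\begin{gathered}
\DD(X^H\mid\alpha^H)\le\DD(X\mid\alpha),\\
\Delta(X\mid\alpha)\le p\,\DD(X\bmod H\mid\alpha)+\Delta(X^H\mid\alpha^H).
\end{gathered}
\end{equation}

\begin{lemma}[Regularisation]\label{reg}
For any source and any $\delta>0$ there is $H\le V$ with $\log|V/H|\le O_p(\DD(X\mid\alpha)/\delta)$ such that $(X^H,\alpha^H)$ is strongly $\delta$-spread.
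\end{lemma}

\begin{proof}
For $L\le\F_p^E$ put $f_L(H):=\DD(\XX\bmod H\otimes L\mid\aal)$. This lies between $0$ and $p^2\DD(X\mid\alpha)$, and is non-increasing in $H$. Choose $H$ to maximise $\sum_Lf_L(H)-\delta\log|V/H|$. Comparison with $H=V$ gives the bound on $|V/H|$. For $H'\le H$ and every $L$, maximality gives
\[
f_L(H')-f_L(H)\le\delta\log|H/H'|.
\]
The left side is the deficiency of $\XX\bmod H'\otimes L$, inside a coset of $(H/H')\otimes L$, given $(\XX\bmod H\otimes L,\aal)$. Take $L:=\bigcap_i\ker\phi_i$. The conditioning is then equivalent to conditioning on the $\phi_i(\XX^H)$ and on $\aal^H$. Under this conditioning, $\phi(\XX^H)\bmod H'$ is the image of $\XX\bmod H'\otimes L$ under an affine map onto $H/H'$, because $\phi$ does not vanish on $L$. The claim follows.
\end{proof}

The first half of the next proof is the entropic Balog--Szemer\'edi--Gowers computation used in \cite{ggmt1,ggmt2}.

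\begin{lemma}\label{endgame}
Let $T_1,T_2$ be random variables in $V$, put $T_3:=T_1-T_2$, and suppose that $\II(T_i;T_j\mid\omega)\le I$ for all $i\ne j$. Put $\zeta:=(\omega,T_2)$. If $(Y,\gamma)$ is a $\delta$-spread source independent of $(T_1,\zeta)$, with $\delta\le1$, then
\[
\DD(T_1-Y\mid\zeta,\gamma)\le O_p(I)+\delta\,\DD(T_1\mid\zeta).
\]
\end{lemma}

\begin{proof}
In this paragraph all entropies are conditioned on $\omega$. Write $h_i:=\HH(T_i)$ and $h:=\HH(T_1,T_2)$, so that $h\le h_i+h_j\le h+I$ for $i\ne j$. Let $T_1'$ be a conditionally independent copy of $T_1$ given $\zeta$, and put $T_3':=T_1'-T_2$. The pairs $(T_1,T_1')$ and $(T_3,T_3')$ each determine $T_1-T_1'$. Together they determine $(T_1,T_1',T_2)$, which has entropy $2h-h_2$. By submodularity,
\[
\HH(T_1-T_1')\le2h_1+2h_3-(2h-h_2)\le h_2+2I.
\]
Also $2h_2=(h_1+h_2)+(h_2+h_3)-(h_1+h_3)\le h+2I$. Therefore $\HH(T_1-T_1')\le h-h_2+4I$, and so
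\[
\HH(T_1-T_1'\mid\zeta)-\HH(T_1\mid\zeta)\le4I.
\]

Now fix a value of $\zeta$, let $T$ be $T_1$ conditioned on this value, and let $\kappa:=\HH(T-T')-\HH(T)$. Take $H$ from Theorem \ref{pfr}(ii). Since $\HH(T+U_H)\ge\max(\HH(T),\log|H|)$, we have
\[
\log|H|-\HH(T\mid T\bmod H)\le O_p(\kappa),\qquad\log|V/H|\le\DD(T)+O_p(\kappa).
\]
Split $\DD(T-Y\mid\gamma)$ into the deficiency modulo $H$ and the deficiency inside cosets of $H$. Conditioning the first part on $T$ and the second on $Y$ gives
\[
\DD(T-Y\mid\gamma)\le\DD(Y\bmod H\mid\gamma)+O_p(\kappa)\le\delta\,\DD(T)+O_p(\kappa).
\]
The mean of $\kappa$ is at most $4I$, so averaging over $\zeta$ finishes the proof.
\end{proof}

\begin{proposition}[Spread sources mix]\label{mix}
For every $\lambda>0$ there is $\delta=\delta(p,\lambda)>0$ such that every $\delta$-spread source satisfies $\Delta(X\mid\alpha)\le\lambda\,\DD(X\mid\alpha)$.
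\end{proposition}

\begin{proof}
Call $\lambda>0$ \emph{admissible} if such a $\delta$ exists. Then $p$ is admissible. We shall find $C_0=C_0(p)$ such that, if $\lambda$ is admissible, then so is every number greater than
\[
\lambda^+:=\frac{(1+C_0)\lambda}{1+C_0+\lambda/p}.
\]
This forces the infimum of the admissible numbers to be zero.

Let $\lambda$ be admissible, and let $\delta\le1$ be small enough to witness this. Suppose first that $(X,\alpha)$ is \emph{strongly} $\delta$-spread. Write $k:=\DD(X\mid\alpha)$ and $\Delta:=\Delta(X\mid\alpha)$. For $L,L'\le\F_p^E$ let $\XX_L:=\XX\bmod V\otimes L$ and $e(L):=\DD(\XX_L\mid\aal)$, and put
\[
I(L,L'):=\II(\XX_L;\XX_{L'}\mid\XX_{L+L'},\aal)=e(L\cap L')+e(L+L')-e(L)-e(L').
\]
Let $f_1,f_2,f_3\in\F_p^E$ be the functions $r$, $c$ and $r+c$, reduced modulo $p$. Let $L_i$ be the space of all functions of $f_i$, and let $L_0$ be the space of constants. Any two of the $f_i$ form a coordinate system on $E$. Hence, for distinct $i,j\in\{1,2,3\}$, we have $L_i\cap L_j=L_0$ and $e(L_i)=p\Delta$, and the number $I:=I(L_i,L_j)$ does not depend on $i,j$.

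\emph{Step 1: an upper bound for $I$.} Put $Q_{r0}:=X_{r1}$ and $Q_{rc}:=X_{rc}-X_{r,c+1}$ for $1\le c<p$. Let $\beta_{rc}$ consist of the $Q_{rc'}$ with $c'>c$ and the $\alpha_{rc'}$ with $c'\ge c$. For fixed $c$, the sources $(Q_{rc},\beta_{rc})$ are independent copies of one $\delta$-spread source. Write $k_c$ and $\Delta_c$ for its values of $\DD$ and $\Delta$. The chain rule along a row gives
\[
k_1+\dots+k_{p-1}=\Delta,\qquad k_0=pk-\Delta.
\]
Given the differences within each row, $\XX_{L_0}$ is equivalent to the differences within the first column. Thus $e(L_0)-e(L_1)=\Delta_0$. Also $\XX_{L_1+L_2}$ is equivalent to $(Q_{rc}-Q_{r+1,c})_{1\le r,c<p}$. Reveal these variables in decreasing order of $c$, and at stage $c$ condition further on all the $Q_{rc'}$ with $c'>c$. This shows that $e(L_1+L_2)\le\Delta_1+\dots+\Delta_{p-1}$. Therefore
\begin{equation}\label{chain}
p\Delta+I=e(L_0)-e(L_1)+e(L_1+L_2)\le\Delta_0+\Delta_1+\dots+\Delta_{p-1}.
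\end{equation}
Admissibility gives $\Delta_c\le\lambda k_c$ for each $c$, and so
\begin{equation}\label{Ibound}
I\le p(\lambda k-\Delta).
\end{equation}

\emph{Step 2: a second bound for $\Delta_c$ when $c\ge1$.} Let $L_i':=L_0+\langle f_i\rangle\le L_i$ and $L':=L_0+\langle f_1,f_2\rangle$. For $i\ne j$, expanding in terms of $e$ gives
\[
I(L_i,L_j)=I(L_i',L_j')+I(L_i'+L_j',L_j)+I(L_i,L_i'+L_j),
\]
so $I(L_i',L_j')\le I$. Put
\[
\omega:=(\XX_{L'},\aal),\qquad T_1:=X_{21}-X_{11},\qquad T_2:=X_{12}-X_{11}.
\]
Given $\omega$, the variables $\XX_{L_1'}$, $\XX_{L_2'}$, $\XX_{L_3'}$ are equivalent to $T_2$, $T_1$, $T_1-T_2$ respectively. So Lemma \ref{endgame} applies, with $\zeta$ equivalent to $(\XX_{L_1'},\aal)$. Moreover $\DD(T_1\mid\zeta)=e(L_0)-e(L_1')\le p^2k$.

Fix $c\ge1$. By the chain rule,
\[
\Delta_c=\sum_{r=1}^{p-1}\DD(Q_{rc}-Q_{r+1,c}\mid\beta_{rc},\gamma_r),
\]
where $\gamma_r$ consists of the $\beta_{r'c}$ and the $Q_{r'c}-Q_{r'+1,c}$ with $r'>r$. The source $(Q_{r+1,c},\gamma_r)$ is a derived source, hence $\delta$-spread, and it is independent of $(Q_{rc},\beta_{rc})$.

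Now $\zeta$ determines $\aal$ and all differences within the first row. Relabel the position $(r,c)$ as $(2,1)$, and the positions $(r,c+1),\dots,(r,p)$ as $(1,1),\dots,(1,p-c)$. This shows that $(Q_{rc},\beta_{rc})$ has the same law as $T_1$ paired with a function of $\zeta$. Since further conditioning does not decrease deficiency, Lemma \ref{endgame} bounds each summand above by $O_p(I)+\delta p^2k$. Thus, for some $C_0=C_0(p)$,
\[
\Delta_1+\dots+\Delta_{p-1}\le C_0I+p^4\delta k.
\]

\emph{Step 3: conclusion.} Insert this bound, \eqref{Ibound} and $\Delta_0\le\lambda(pk-\Delta)$ into \eqref{chain}. We obtain
\[
p\Delta\le\lambda(pk-\Delta)+C_0p(\lambda k-\Delta)+p^4\delta k,
\]
and hence $\Delta\le(\lambda^++p^3\delta)k$.

Finally, let $(X,\alpha)$ be any $\delta'$-spread source. Take $H$ from Lemma \ref{reg} with parameter $\delta$, and apply the bound just proved to $(X^H,\alpha^H)$. By \eqref{restrict},
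\[
\Delta(X\mid\alpha)\le\big(O_p(\delta'/\delta)+\lambda^++p^3\delta\big)\DD(X\mid\alpha).
\]
It remains to take $\delta$ small, and then $\delta'$ much smaller.
\end{proof}

\begin{corollary}\label{base}
The class of vector spaces over $\F_p$ has the Bogolyubov property.
\end{corollary}

\begin{proof}
Let $\Gamma,A,B$ be as in Definition \ref{bogdef}. By Theorem \ref{pfr}(i) there are a subspace $V$ with $|V|\le|\Gamma|$ and sets $A'\subset A$, $B'\subset B$, each lying in a coset of $V$, with $|A'|,|B'|\ge K^{-M}|\Gamma|$ and $M=O_p(1)$. Let $\alpha$ be a fair coin. According to its value, let $X$ be uniform on a translate in $V$ of $A'$ or of $-B'$. Then $\DD(X\mid\alpha)\le M\log K$.

Lemma \ref{reg} and Proposition \ref{mix} give $H\le V$ with $|V/H|\le K^{O_{p,\eps}(1)}$ and $\Delta(X^H\mid\alpha^H)\le\eps\log K$. Keep only the first difference in the definition of $\Delta$, and restrict to the event, of probability $1/4$, that the first two coins select $A'$ and $-B'$. For $Z:=U_{A'}+U_{B'}$ we get
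\[
\HH(Z\mid Z+H)\ge\HH(Z\mid U_{A'}+H,U_{B'}+H)\ge\log|H|-4\eps\log K.
\]
By \eqref{blur}, \eqref{popular} and Lemma \ref{rich}, for large $K$ some coset of $H$ contains at least $K^{-O(\eps)}|H|$ elements of $P_{2M+2}$. Since $|V|\ge K^{-M}|\Gamma|$, the claim follows on rescaling $\eps$.
\end{proof}

\section{Extensions with abelian kernel}\label{ext-sec}

Throughout this section we fix a prime $p$, a class $\mathcal Q$ with the Bogolyubov property, and a number $\eps>0$ smaller than a suitable absolute constant. Let $N$ be a normal elementary abelian $p$-subgroup of $G$ with $G/N\in\mathcal Q$. Let $\Gamma,A,B\subset G$ be as in Definition \ref{bogdef}, and let $\pi,\Lambda$ be as in Lemma \ref{fibres}.

A quantity is \emph{bounded} if it is bounded in terms of $p,\mathcal Q,\eps$. We assume that $K$ is sufficiently large in terms of these. The constants in $O(\eps)$ are absolute.

Put $k:=\log K$ and $Y:=U_B$. A subset of $A$ is \emph{$M$-large} if it has at least $K^{-M}|\Gamma|$ elements. For $A'\subset A$ and a finite subgroup $W\le N$, define
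\[
h(A',W):=\HH(U_WU_{A'}Y),\qquad h(A'):=h(A',\{1\}),\qquad u(W):=\frac1k\log\frac{|W|}{\Lambda}.
\]
From \eqref{blur} and Lemma \ref{fibres}(ii) we have
\begin{equation}\label{basic}
\begin{gathered}
\log|B|\le h(A')\le\log|B|+2k,\\
h(A',W)\ge h(A')+k\,(u(W)-1)_+.
\end{gathered}
\end{equation}

\begin{lemma}[Trimming]\label{trim}
Suppose that $h:=h(A',W)\le\log|B|+3k$. Let $\mu$ be the law of $U_WU_{A'}Y$, and let $0<\eta\le1$. Then there is $A^*\subset A'$ with $|A^*|\ge\eta|A'|/4$ such that
\[
\HH(U_WXY)\le\EE\log\frac1{\mu(XY)}\le h+\eta k
\]
for every random variable $X$ in $A^*$ that is independent of $Y$.
\end{lemma}

\begin{proof}
The first inequality is Gibbs' inequality, since $\mu$ is left $W$-invariant. The function $c(a):=\EE\log(1/\mu(aY))$ has mean $h$ on $A'$, and $c(a)\ge\log|B|$ by Gibbs' inequality again. Markov's inequality, applied to $c-\log|B|$, shows that $A^*:=\{a\in A':c(a)\le h+\eta k\}$ has the stated size.
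\end{proof}

The Bogolyubov properties of $N$ and $G/N$ enter only through the next lemma.

\begin{lemma}[Popular translations]\label{translations}
There is an increasing function $F:\mathbf N\to\mathbf N$, depending only on $p,\mathcal Q,\eps$ and satisfying $F(M)\ge M$, with the following property. Let $M$ be bounded, let $A'$ be $M$-large, and let $S$ be the set of $g\in G$ for which $A'\cap gA'$ is $F(M)$-large.
\begin{itemize}
\item[(i)] There are a finite subgroup $W_0\le N$ and $x\in N$ with $u(W_0)\ge-F(M)$ and $|S\cap W_0x|\ge\frac12K^{-\eps}|W_0|$.
\item[(ii)] There are a finite subgroup $\bar H\le G/N$ and $\bar x\in G/N$ with $|\bar H|\ge K^{-F(M)}|\pi(\Gamma)|$ and $|\pi(S)\cap\bar H\bar x|\ge|\bar H|/K$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $M_*:=M+3$. Call a coset of $N$ \emph{heavy} if it contains at least $K^{-M_*}\Lambda$ elements of $A'$. By Lemma \ref{fibres}(iii) there are at least $K^{-M_*}|\pi(\Gamma)|$ heavy cosets. Let $C$ be the constant of Remark \ref{rescale} for the parameters $\eps,M_*$, chosen to work both for $\mathcal Q$ and (by Corollary \ref{base}) for $\F_p$-vector spaces. We take $F(M)\ge2C+2M_*+2$.

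(i) The number of pairs $(a,a')\in A'\times A'$ with $aa'^{-1}\in N\setminus S$ is at most $\Lambda K^{-F(M)}|\Gamma|\le K^{-F(M)}\Lambda^2|\pi(\Gamma)|$. So some heavy coset contains at most $K^{M_*-F(M)}\Lambda^2$ such pairs. Write its intersection with $A'$ as $Da_0$, where $a_0\in A'$ and $D\subset\Gamma^2\cap N$.

Apply the Bogolyubov property to $D,D^{-1}\subset\Gamma^2\cap N$. We obtain $W_0$ with $|W_0|\ge K^{-C}\Lambda$, and at least $K^{-\eps}|W_0|$ elements of a coset $W_0x$ which each have at least $K^{-C}\Lambda$ representations $dd'^{-1}$. At most $K^{C+M_*-F(M)}\Lambda\le\frac12K^{-\eps}|W_0|$ of these elements lie outside $S$.

(ii) Apply the Bogolyubov property to the set of heavy cosets and its inverse, inside $\pi(\Gamma)$. We obtain $\bar H$ with $|\bar H|\ge K^{-C}|\pi(\Gamma)|$, and at least $|\bar H|/K$ elements $s$ of a coset $\bar H\bar x$ which each have at least $K^{-C}|\pi(\Gamma)|$ representations. For each such $s$ there are at least $K^{-C-2M_*}\Lambda^2|\pi(\Gamma)|$ pairs $(a,a')\in A'\times A'$ with $\pi(aa'^{-1})=s$. The element $aa'^{-1}$ takes at most $K\Lambda$ values. One of them therefore occurs at least $K^{-C-2M_*-1}|\Gamma|$ times, and so lies in $S$.
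\end{proof}

For $\xi\in\ell^2(G)$ write $(g\xi)(z):=\xi(g^{-1}z)$. The point of the next proposition is that the loss $\rho(M)$ in (iii) is exponentially small in terms of the loss $M$ in (ii).

\begin{proposition}[An almost invariant function]\label{invariant}
Put $\rho(M):=\eps2^{-M/\eps-3}$. There exist bounded numbers $M,C\ge1$, finite subgroups $W\le N$ and $\bar H\le G/N$, finite sets $R,\Sigma_0\subset G$, and a function $\xi\ge0$ supported on $R$ with $\|\xi\|_2\le1$, such that:
\begin{itemize}
\item[(i)] $R$ is a union of cosets $Wz$, each containing at least $K^{-O(\eps)}|W|$ elements of $P_C(A,B)$;
\item[(ii)] $|\bar H|\ge K^{-C}|\pi(\Gamma)|$, the set $\pi(\Sigma_0)$ lies in a right coset of $\bar H$, and $|\Sigma_0|\ge K^{-M}\Lambda|\bar H|$;
\item[(iii)] $\langle g\xi,\xi\rangle\ge K^{-\rho(M)}$ for all $g\in\Sigma_0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\psi(u):=2u+\sqrt{1+u^2}$. This function is increasing and strictly convex, and $u\le\psi(u)\le2u+|u|+1$. To each positive integer $M_1$ we attach the parameters
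\[
M_2:=F(M_1+1),\qquad\gamma:=\eps/M_2,\qquad M:=8M_2+1,\qquad\tau:=\rho(M)/40.
\]
We also choose $\eta\in(0,\tau]$ so small that
\begin{equation}\label{convex}
\gamma\big(\psi(u+t)+\psi(u-t)-2\psi(u)\big)>4\eta\qquad\text{whenever }|u|\le8M_2,\ t\ge\tau.
\end{equation}
Let $F^*(M_1)$ be the result of applying the map $n\mapsto F(n+1)$ to $M_2$ a total of $\lceil3/\eta\rceil+1$ times. None of these choices depends on $G,\Gamma,A,B$ or $K$.

\emph{Step 1: stabilising the entropy.} Start with the $1$-large set $A$. If the current set is $M_1$-large and has an $F^*(M_1)$-large subset on which $h(\cdot)$ is smaller by more than $\eps k$, pass to that subset and replace $M_1$ by $F^*(M_1)$. By \eqref{basic} this stops within $2/\eps$ steps, so the final $M_1$ is bounded. We now fix this $M_1$ and the parameters attached to it.

Let $h_1$ be the final value of $h(\cdot)$. Apply Lemma \ref{trim} with the trivial subgroup and with $\eps$ in place of $\eta$. This gives an $(M_1+1)$-large set $A_1$ such that
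\begin{align}
\HH(XY)&\le h_1+\eps k&&\text{for all $X$ in $A_1$ independent of $Y$},\label{upper}\\
h(A')&\ge h_1-\eps k&&\text{for all $F^*(M_1)$-large $A'\subset A_1$}.\label{lower}
\end{align}

\emph{Step 2: a first subgroup of $N$.} Apply Lemma \ref{translations}(i) to $A_1$. Choose $g$ uniformly from $S\cap W_0x$ and then $X$ uniformly from $A_1\cap gA_1$, independently of $Y$. Put $Z:=XY$ and $Z':=g^{-1}Z$. By \eqref{upper} and \eqref{lower},
\[
\HH(g\mid Z')=\HH(g)+\HH(Z'\mid g)-\HH(Z')\ge\log|W_0|-4\eps k.
\]
The coset $W_0Z=W_0xZ'$ is determined by $Z'$, so $\HH(Z\mid W_0Z)\ge\HH(Z\mid Z')=\HH(g\mid Z')$. By \eqref{blur} and \eqref{upper}, $\HH(U_{W_0}Z)\le h_1+5\eps k$. Conditioning on a suitable value of $g$, we find an $M_2$-large set $A_2\subset A_1$ with
\[
h(A_2,W_0)\le h_1+5\eps k,\qquad u(W_0)\ge-M_2.
\]

\emph{Step 3: optimising the subgroup.} Define
\[
\Theta(A',W):=\frac{h(A',W)-h_1}{k}-\gamma\psi(u(W)).
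\]
Then $\Theta(A_2,W_0)\le6\eps$. On the other hand $(u-1)_+-\gamma\psi(u)\ge-4\gamma$ for all $u$, so $\Theta\ge-2-4\gamma$ everywhere by \eqref{basic}.

Starting from $(A_2,W_0)$, lower $\Theta$ by more than $\eta$ for as long as possible. At each step we may pass from an $n$-large set to an $F(n+1)$-large subset, and may change the subgroup arbitrarily. This stops within $3/\eta$ steps. We reach a pair $(A_3,W)$, with $A_3\subset A_2$ being $M_3$-large and $F(M_3+1)\le F^*(M_1)$, such that $\Theta(A_3,W)\le6\eps$ and
\begin{equation}\label{minimal}
\Theta(A',W')\ge\Theta(A_3,W)-\eta
\end{equation}
for all $F(M_3+1)$-large $A'\subset A_3$ and all finite $W'\le N$.

Write $u:=u(W)$ and $h:=h(A_3,W)$. By \eqref{basic} and \eqref{lower} we have $(u-1)_+-\gamma\psi(u)\le7\eps$. The upper bound for $\psi$ then gives
\begin{equation}\label{range}
-8M_2\le u\le2,\qquad h\le h_1+(6\eps+\gamma\psi(2))k\le h_1+13\eps k.
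\end{equation}

\emph{Step 4: the function $\xi$.} Let $\mu$ and $A^*$ be given by Lemma \ref{trim} for $A_3,W,\eta$, and put $Z^*:=U_{A^*}Y$. By \eqref{lower} and \eqref{range},
\[
\HH(U_WZ^*)-\HH(Z^*)\le15\eps k.
\]
By \eqref{popular} and Lemma \ref{rich} there is a set $R$ obeying (i), for any $C\ge2M_3+4$, with $\PP(Z^*\in R)\ge0.98$. The set
\[
A_4:=\{a\in A^*:\PP(aY\in R)\ge0.9\}
\]
contains at least half of $A^*$, so it is $(M_3+1)$-large. Put $\xi:=\mu^{1/2}1_R$. This function is left $W$-invariant.

\emph{Step 5: $W$ is almost normal.} Let $g$ be such that $A':=A_4\cap gA_4$ is $F(M_3+1)$-large. Put
\[
Z:=U_{A'}Y,\qquad W':=gWg^{-1}\le N,\qquad t:=\frac1k\log[W:W\cap W'].
\]
Both $A'$ and $g^{-1}A'$ lie in $A^*$, and $h(A',W')=h(g^{-1}A',W)$. So $h(A',W)$ and $h(A',W')$ are both at most $h+\eta k$.

As $N$ is abelian, $WW'$ is a subgroup, with $u(WW')=u+t$ and $u(W\cap W')=u-t$. The cosets $WZ$ and $W'Z$ each determine $WW'Z$, and together they determine $(W\cap W')Z$. Submodularity and \eqref{blur} give
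\[
h(A',WW')+h(A',W\cap W')\le h(A',W)+h(A',W')\le2h+2\eta k.
\]
Applying \eqref{minimal} to the two terms on the left, we get
\[
\gamma\big(\psi(u+t)+\psi(u-t)-2\psi(u)\big)\le4\eta.
\]
Hence $t\le\tau$ by \eqref{convex} and \eqref{range}.

\emph{Step 6: $\xi$ is almost invariant.} With the same $g$, let $\nu$ be the law of $U_{W\cap W'}Z$. By \eqref{blur} and \eqref{minimal}, its entropy is at least $h(A',W)-tk\ge h-2\tau k$. Since $\mu$ is $W$-invariant, Lemma \ref{trim} gives $\sum\nu\log(1/\mu)\le h+\tau k$. Therefore $\sum\nu\log(\nu/\mu)\le3\tau k$.

The negative terms of this sum total at least $-1$. By Markov's inequality, $\mu\ge e^{-10}K^{-30\tau}\nu$ outside a set of $\nu$-measure at most $0.1$. The same argument, applied to $g^{-1}A'$, gives the same bound for the $W'$-invariant measure $g\mu$. Also $\nu(R),\nu(gR)\ge0.9$ by the definition of $A_4$. Hence
\[
\langle g\xi,\xi\rangle=\sum_{z\in R\cap gR}\mu(z)^{1/2}(g\mu)(z)^{1/2}\ge0.6\,e^{-10}K^{-30\tau}\ge K^{-\rho(M)}.
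\]
Since $\xi$ is $W$-invariant, the same bound holds for every element of $Wg$.

Finally, apply Lemma \ref{translations}(ii) to $A_4$, and put $\Sigma_0:=W\cdot(S\cap\pi^{-1}(\bar H\bar x))$. We have just proved (iii). Since $|\Sigma_0|\ge|W||\bar H|/K$, part (ii) follows from \eqref{range}.
\end{proof}

\begin{proposition}[Extension]\label{extension}
The class of groups $G$ having a normal elementary abelian $p$-subgroup $N$ with $G/N\in\mathcal Q$ has the weak Bogolyubov property.
\end{proposition}

\begin{proof}
Take the objects given by Proposition \ref{invariant}. By (i) and Lemma \ref{fibres}(ii), each coset of $N$ contains at most $K^2\Lambda$ elements of $R$. Write $\xi_q$ for the restriction of $\xi$ to $\pi^{-1}(q)$. For every $s\in G/N$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{count}
\sum_{g\in\pi^{-1}(s)}\langle g\xi,\xi\rangle=\sum_q\|\xi_q\|_1\|\xi_{sq}\|_1\le K^2\Lambda.
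\end{equation}

Let $J:=\lceil M/\eps\rceil$, $\theta_0:=K^{-\rho(M)}$ and $\theta_{j+1}:=\theta_j^2/2$. The choice of $\rho$ ensures that $\theta_{J+1}\ge K^{-\eps}$. For $j\ge1$ put
\[
\Sigma_j:=\{g\in\pi^{-1}(\bar H):\langle g\xi,\xi\rangle\ge\theta_j\}.
\]
For each $j\ge0$ we have
\[
\EE_{g,g'\in\Sigma_j}\langle g'g^{-1}\xi,\xi\rangle=\big\|\EE_{g\in\Sigma_j}g^{-1}\xi\big\|_2^2\ge\big(\EE_{g\in\Sigma_j}\langle g^{-1}\xi,\xi\rangle\big)^2\ge\theta_j^2.
\]
Thus $g'g^{-1}\in\Sigma_{j+1}$ for a proportion at least $\theta_{j+1}$ of the pairs $g,g'\in\Sigma_j$. In particular
\[
|\Sigma_1|\ge\theta_1|\Sigma_0|\ge K^{-M-\eps}\Lambda|\bar H|,
\]
while \eqref{count} gives $|\Sigma_{J+1}|\le K^{2+\eps}\Lambda|\bar H|$. So there is $1\le j\le J$ with $|\Sigma_{j+1}|\le K^{4\eps}|\Sigma_j|$.

By Cauchy--Schwarz, the sets $\Sigma_j,\Sigma_j^{-1}$ satisfy the hypothesis of Theorem \ref{taothm}(iii) with parameter $K^{6\eps}$. We obtain a $K^{O(\eps)}$-approximate group $\Gamma'$ and a set $T=\Sigma_j\cap y\Gamma'$ such that $|T|$, $|\Gamma'|$ and $|\Sigma_j|$ agree up to factors of $K^{O(\eps)}$. Since $\Sigma_j\supset\Sigma_1$ and $\Lambda|\bar H|\ge K^{-C}|\Gamma|$, we have $|\Gamma'|\ge K^{-C-M-1}|\Gamma|$.

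It remains to locate popular products in a translate of $\Gamma'$. By the inequality of arithmetic and geometric means,
\[
K^{-\eps}|T|\le\sum_{g\in T}\sum_z\xi(g^{-1}z)\xi(z)\le\frac12\sum_z\xi(z)^2\big(|Tz\cap R|+|T^{-1}z\cap R|\big).
\]
So some two-sided translate $y_1\Gamma'y_2$ contains at least $K^{-O(\eps)}|\Gamma'|$ elements of $R$. By Proposition \ref{invariant}(i) and averaging over $w\in W$, some $wy_1\Gamma'y_2$ contains at least $K^{-O(\eps)}|\Gamma'|$ elements of $P_C(A,B)$. This set is a right translate of a conjugate of $\Gamma'$. The claim follows on rescaling $\eps$.
\end{proof}

\section{Inverse theorems}\label{inv-sec}

To close the induction we must turn the approximate groups of Proposition \ref{extension} into subgroups.

\begin{proposition}\label{upgrade}
Let $\mathcal G$ be a class of groups of exponent $m$ with the weak Bogolyubov property.
\begin{itemize}
\item[(i)] There is $C_1$ such that, for every $K\ge2$ and every $K$-approximate subgroup $\Gamma$ of a group in $\mathcal G$, some finite subgroup $H$ satisfies
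\[
|\Gamma H|=|H\Gamma|\le K^{C_1}\min(|\Gamma|,|H|).
\]
\item[(ii)] $\mathcal G$ has the Bogolyubov property.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $C$ be the constant in the weak property for $\eps=1/2$. If $K\ge C$, apply that property with $A=B=\Gamma$. We obtain a $K^{1/2}$-approximate group $\Gamma_1$ with $|\Gamma_1|\ge K^{-C}|\Gamma|$, and a set $D=\Gamma_1\cap\Gamma^2x^{-1}$ with $|D|\ge K^{-1/2}|\Gamma_1|$. By Theorem \ref{taothm}(i),
\[
|\Gamma_1\Gamma|\le\frac{|\Gamma_1D|\,|D^{-1}\Gamma|}{|D|}\le\frac{|\Gamma_1^2|\,|\Gamma^3|}{|D|}\le K^3|\Gamma|.
\]
Hence $d(\Gamma,\Gamma_1)\le(3+C/2)\log K$.

Repeating this, we obtain $K^{2^{-i}}$-approximate groups $\Gamma_i$, and we stop as soon as $K^{2^{-i}}<C$. Summing a geometric series gives $d(\Gamma,\Gamma_i)\le(6+C)\log K$. Theorem \ref{hruthm} gives a subgroup $H\subset\Gamma_i^4$ with $d(\Gamma_i,H)=O_{C,m}(1)$. Thus $d(\Gamma,H)=O_{C,m}(\log K)$. Since $|\Gamma H|\ge\max(|\Gamma|,|H|)$, this proves (i).

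(ii) Apply (i) to the $K^\eps$-approximate group $\Gamma'$ given by the weak property. It is covered by at most $K^{C_1\eps}$ right cosets of a subgroup $H$ whose size is within a factor $K^{C_1\eps}$ of $|\Gamma'|$. By the pigeonhole principle, some right coset of $H$ contains at least $K^{-(2C_1+1)\eps}|H|$ popular products. As $C_1$ does not depend on $\eps$, we may rescale $\eps$.
\end{proof}

\begin{theorem}\label{solvable}
The class of solvable groups of exponent $m$ and derived length at most $\ell$ has the Bogolyubov property.
\end{theorem}

\begin{proof}
Let $\mathcal G_j$ be the class of groups $G$ of exponent $m$ having normal subgroups $G=N_0\ge\dots\ge N_j=\{1\}$ with elementary abelian factors. The class $\mathcal G_0$ trivially has the Bogolyubov property. If $\mathcal G_j$ has it, then Proposition \ref{extension}, applied for each prime $p$ dividing $m$, shows that $\mathcal G_{j+1}$ has the weak property. By Proposition \ref{upgrade} it has the full property.

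Write $m=p_1\cdots p_r$ as a product of primes. Each factor $D$ of the derived series has the characteristic series $D\ge p_1D\ge p_1p_2D\ge\cdots$. So the groups in the theorem all lie in $\mathcal G_{\ell r}$.
\end{proof}

We can now prove the inverse theorem.

\begin{theorem}[Polynomial Freiman--Ruzsa theorem for solvable groups]\label{main}
For all $m,\ell$ there is $C=C(m,\ell)$ with the following property. Let $G$ be a solvable group of exponent $m$ and derived length at most $\ell$, let $A,B\subset G$ be finite and non-empty, and let $K\ge2$.
\begin{itemize}
\item[(i)] If $|AB|\le K|A|^{1/2}|B|^{1/2}$, then there are a subgroup $H$ with $|H|\le\min(|A|,|B|)$ and a set $X$ with $|X|\le K^C$ such that $A\subset XH$ and $B\subset HX$.
\item[(ii)] If $ab=a'b'$ has at least $|A|^{3/2}|B|^{3/2}/K$ solutions with $a,a'\in A$ and $b,b'\in B$, then there are a subgroup $H$ with $|H|\le\min(|A|,|B|)$ and elements $x,y$ such that $|A\cap xH|\ge K^{-C}|A|$ and $|B\cap Hy|\ge K^{-C}|B|$.
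\end{itemize}
\end{theorem}

\begin{proof}
Let $\Gamma$ be the approximate group given by part (ii) or part (iii) of Theorem \ref{taothm} respectively. In both cases $|A|$ and $|B|$ agree up to a factor $K^{O(1)}$, so $|\Gamma|\le K^{O(1)}\min(|A|,|B|)$. By Theorem \ref{solvable} and Proposition \ref{upgrade}(i), $\Gamma$ is covered by $K^{O_{m,\ell}(1)}$ left cosets, and by as many right cosets, of a subgroup $H_0$ with $|H_0|\le K^{O_{m,\ell}(1)}|\Gamma|$.

The composition factors of $H_0$ have order at most $m$. So $H_0$ has a subgroup $H$ with $|H|\le\min(|A|,|B|)$ and index at most $K^{O_{m,\ell}(1)}$. Covering $\Gamma$ by cosets of $H$ gives (i), and the pigeonhole principle gives (ii).
\end{proof}

\begin{remark}
Both parts can be reversed with polynomial losses. For instance, the conclusion of (i) implies $|AB|\le|XHX|\le K^{2C}\min(|A|,|B|)$.
\end{remark}

\begin{corollary}[Approximate polynomial Bogolyubov theorem]\label{bog}
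For all $m,\ell$ and $\eps>0$ there is $C$ with the following property. Let $G,A,B$ be as in Theorem \ref{main}(i), with $K\ge C$. Then there are a finite subgroup $H$ with $|H|\ge K^{-C}|A|$ and an element $x$ with $|AB\cap Hx|\ge K^{-\eps}|H|$.
\end{corollary}

\begin{proof}
Take $\Gamma$ from Theorem \ref{taothm}(ii); then $|\Gamma|\ge K^{-O(1)}|A|$. There are $y,z$ such that $yA\cap\Gamma$ and $Bz\cap\Gamma$ each have at least $K^{-O(1)}|\Gamma|$ elements. Apply Theorem \ref{solvable} and Remark \ref{rescale} to these two sets. Then translate back, which replaces the subgroup by a conjugate.
\end{proof}

\begin{remark}
The exponent in Theorem \ref{main} must depend on $m$, as one sees from an interval of length $(m-1)/2$ in $\mathbf Z/m\mathbf Z$ with $m$ a large prime. We do not know whether it must depend on $\ell$. Because of the appeal to Theorem \ref{hruthm}, the proof as written gives no explicit value for it.
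\end{remark}

\end{document}
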